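# A universal power law for the transition from quasiperiodicity to chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an analytic family of circle maps crossing the line of cubic critical maps, and let $\varepsilon$ be the signed distance to that line. We prove that for $\varepsilon>0$ the parameters with irrational rotation number have measure comparable to $\varepsilon^\beta$. For $\varepsilon<0$ the chaotic parameters have measure comparable to $|\varepsilon|^\beta$. The exponent $\beta$ is the same on both sides and for all families. The first law was observed numerically by Jensen, Bak and Bohr in 1984.

## 1. Introduction

The basic model for the onset of chaos in a system with two competing frequencies is Arnold's family
$$f_{t,\varepsilon}(x)=x+t-\frac{1-\varepsilon}{2\pi}\sin 2\pi x. \tag{1.1}$$
For small $\varepsilon>0$ these maps are diffeomorphisms of $\mathbb T=\mathbb R/\mathbb Z$, and the rotation number $\rho$ is irrational for a set of $t$ of positive measure [A, H1]. At $\varepsilon=0$ a cubic critical point appears, and this measure is zero [S]. For $\varepsilon<0$ the maps fold, resonances overlap, and chaos sets in. Jensen, Bak and Bohr [JBB] found numerically that the measure of the quasiperiodic parameters vanishes like $\varepsilon^\beta$, with $\beta\approx0.34$.

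Renormalization was brought into the subject to explain exponents of this kind [FKS, ORSS]. On the critical line it is now well understood. De Faria [dF] proved convergence for bounded combinatorics, and Yampolsky [Y1] constructed the global attractor, which carries all rotation numbers. Hyperbolicity was proved in [Y2], exponential convergence in [dFdM2, KY, GMdM], and $C^1$ rigidity in [KT]. Graczyk and Świątek [GS] showed that the irrational parameters on the critical line have dimension less than one. Goncharuk and Yampolsky [GY] extended renormalization off that line and studied the smoothness of individual tongues.

The law of [JBB] concerns maps that are not critical, and all rotation numbers at once. We know of no earlier rigorous rate on either side of the critical line. We prove the law up to bounded factors, together with its counterpart on the chaotic side.

Call a family $f_{t,\varepsilon}$ *admissible* if it is real analytic in $(x,t,\varepsilon)$ and satisfies the following conditions.

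- $f_{t,\varepsilon}(x+1)=f_{t+1,\varepsilon}(x)=f_{t,\varepsilon}(x)+1$, and $\partial_tf_{t,\varepsilon}>0$.
- $f_{t,0}'>0$ off $\mathbb Z$, while $f_{t,0}'(0)=0$ and $f_{t,0}'''(0)>0$.
- $\partial_\varepsilon f'_{t,\varepsilon}(0)>0$ at $\varepsilon=0$.

**Theorem A.** *There is a number $\beta>0$ with the following property. For every admissible family there is $C>1$ such that, for all small $\varepsilon>0$,*
$$C^{-1}\varepsilon^\beta\le \operatorname{Leb}\{t\in[0,1]:\rho(f_{t,\varepsilon})\notin\mathbb Q\}\le C\varepsilon^\beta .$$

A circle map is *mode-locked* if all its orbits converge to periodic orbits with one and the same rotation number. It is *stochastic* if it has an ergodic absolutely continuous invariant probability measure with positive Lyapunov exponent.

**Theorem B.** *For every admissible family there is $C>1$ such that, for all small $\varepsilon<0$, each of the following properties of $f_{t,\varepsilon}$ holds on a set of $t\in[0,1]$ of measure between $C^{-1}|\varepsilon|^\beta$ and $C|\varepsilon|^\beta$:*

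1. *the map is not mode-locked;*
2. *its rotation interval is not a point;*
3. *its topological entropy is positive;*
4. *it is stochastic.*

*The exponent $\beta$ is that of Theorem A.*

Thus chaos is born at the rate at which quasiperiodicity dies. The exponent can be read off from the critical maps alone. For a word $w$ of $n$ positive integers, let $J_w$ be the interval of $t$ for which the continued fraction of $\rho(f_{t,0})$ begins with $w$. Let $\ell(w)$ be the size of the domain of the $n$-th renormalization. Precise definitions are in §5.

**Theorem C.** *For any admissible family, $\beta$ is the only number $\sigma$ for which the sums*
$$\sum_{|w|=n}|J_w|\,\ell(w)^{-2\sigma}$$
*stay bounded away from $0$ and $\infty$ as $n\to\infty$.*

We do not compute $\beta$, and we do not prove that the measures divided by $|\varepsilon|^\beta$ converge.

The guiding picture goes back to [FKS, ORSS]. Near $0$ the map looks like $x^3+\varepsilon x$, so it should behave as a critical map at scales above $|\varepsilon|^{1/2}$. The core of the proof is the Comparison Theorem 5.2. It says that, down to this scale, dynamical and parameter intervals have the same relative sizes as in the critical Arnold family. The error is a bounded factor, independent of the depth and of the partial quotients. At the scale $|\varepsilon|^{1/2}$, a definite share of each surviving parameter interval is then quasiperiodic or stochastic.

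Our main inputs are the uniform convergence to the attractor [dFdM2, KY] and the Lipschitz estimate of Guarino, Martens and de Melo [GMdM]. Several other tools are adaptations. The gluing in §3 is modelled on cylinder renormalization [Y2]. Lemma 4.1 is a variant of estimates in [KT, GMdM], and Lemma 5.1 is in the spirit of [S, GS]. Lemma 6.3 is a scaled form of Herman's argument for positive measure. Maps with a flat piece are a classical tool for rotation intervals; see [ALM].

## 2. Preliminaries

**Some notations.** We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. The constants $C$, $c>0$ and $\lambda\in(0,1)$ may change from line to line. They depend on the family, but never on $t$, $\varepsilon$ or a word. A *definite neighborhood* of an interval $I$ is its $c|I|$-neighborhood. The Schwarzian derivative is denoted by $\mathcal S$. Rotation numbers are taken modulo $1$ where convenient.

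For a word $w=(a_1,\dots,a_n)$ with convergents $p_k/q_k$, put
$$\operatorname{Cyl}(w)=\{[a_1,\dots,a_{n-1},a_n+x]:0<x<1\}.$$
This is the open interval between $p_n/q_n$ and $(p_n+p_{n-1})/(q_n+q_{n-1})$. Near $0$, an iterate $g^{q_k}$ means $g^{q_k}-p_k$.

**Commuting pairs and partitions.** Let $g$ be a circle homeomorphism with $\rho(g)\in\operatorname{Cyl}(w)$, where $|w|=n\ge1$. Let $I_k$ be the interval between $0$ and $g^{q_k}(0)$, and put
$$A_n=I_{n-1}\cup I_n,\qquad \ell_n=|A_n|.$$
The partition $\mathcal P_n$ has atoms $g^i(I_{n-1})$ for $0\le i<q_n$, and $g^i(I_n)$ for $0\le i<q_{n-1}$.

The renormalization $\mathcal R^ng=(\eta,\xi)$ is the pair $(g^{q_n}|I_{n-1},\,g^{q_{n-1}}|I_n)$, rescaled linearly so that $\eta(0)=-1$. We write
$$y_i=\eta^i(\xi(0)),\qquad \Delta_i=[y_{i+1},y_i].$$
If $\rho(g)$ is irrational, the *height* $a=a_{n+1}$ of the pair is determined by $y_{a+1}<0<y_a$.

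**Real bounds.** Let $\mathcal B(M)$ be the class of $C^3$ circle homeomorphisms whose first three derivatives are bounded by $M$, and which satisfy
$$x^2/M\le g'(x)\le Mx^2,\qquad \mathcal Sg(x)\le M-1/(Mx^2)\qquad(0<|x|\le1/2).$$

**Theorem 2.1** ([S, H2]; see [dFdM1, §3]). *Let $g\in\mathcal B(M)$ and $\rho(g)\in\operatorname{Cyl}(w)$, with $|w|=n$. The following hold with constants depending only on $M$.*

(I) *Adjacent atoms of $\mathcal P_n$ are commensurable. An atom of $\mathcal P_n$ has relative length $O(\lambda^{n-k})$ in the atom of $\mathcal P_k$ containing it.*

(II) *The iterates $g^j$ with $j<q_n$ have bounded distortion on a definite neighborhood of $g(I_{n-1})$. So do those with $j<q_{n-1}$ on a definite neighborhood of $g(I_n)$. Both $g^{q_n}(I_{n-1})$ and $g^{q_{n-1}}(I_n)$ have length $\asymp\ell_n$.*

The proofs rest on the cross-ratio inequality, whose constant is uniform on $\mathcal B(M)$. They apply to rational rotation numbers in the open interval $\operatorname{Cyl}(w)$ as well as to irrational ones. In particular $\ell_1\asymp1$, $\ell_n\asymp\ell_{n-1}$, and $\ell_n\lesssim\lambda^{n-k}\ell_k$.

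**Convergence of renormalization.** Following [GMdM], call a cubic critical $C^3$ commuting pair of height $a$ *$K$-controlled* if:

- $y_0$ and the $C^3$ norms of $\eta$ and $\xi$ are at most $K$;
- $|\Delta_0|$, $|\Delta_{a-1}|$, $y_a$ and $-y_{a+1}$ are at least $1/K$;
- $\eta'\ge1/K$ on $[y_a,y_0]$.

We say *controlled* when $K$ is a uniform constant and both maps have negative Schwarzian derivative. The distance between normalized pairs is the $C^2$ distance after an affine identification of the domains, plus the difference of the values $\xi(0)$.

**Theorem 2.2** (Yoccoz; see [dFdM1]). *For a controlled pair, $|\Delta_i|\asymp\min(i+1,a+1-i)^{-2}$ for $0\le i\le a$.*

**Theorem 2.3** ([GMdM], Key Lemma). *There are $L$ and $\delta_0>0$, depending only on $K$, with the following property. If controlled pairs $\zeta,\tilde\zeta$ have the same irrational rotation number and $\operatorname{dist}(\zeta,\tilde\zeta)<\delta_0$, then $\operatorname{dist}(\mathcal R\zeta,\mathcal R\tilde\zeta)\le L\operatorname{dist}(\zeta,\tilde\zeta)$.*

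**Theorem 2.4** ([dFdM2, KY], as stated in [GMdM, §2]). *Let $\mathcal K$ be a $C^\omega$-compact set of analytic cubic critical commuting pairs. If $\zeta,\tilde\zeta\in\mathcal K$ have the same irrational rotation number, then $\operatorname{dist}(\mathcal R^j\zeta,\mathcal R^j\tilde\zeta)\le C(\mathcal K)\lambda^j$.*

## 3. Renormalization of near-critical maps

**Truncation.** Fix a smooth function $\chi$ equal to $1$ on $[-1/2,1/2]$ and vanishing outside $[-1,1]$. For $f=f_{t,\varepsilon}$ put
$$r=\Lambda|\varepsilon|^{1/2},\qquad V=[-r,r],\qquad \hat f(x)=f(x)-\chi(x/r)\big(f'(0)x+\tfrac12f''(0)x^2\big).$$
For $\varepsilon=0$ put $\hat f=f$.

The $j$-th derivative of the subtracted term is $O(\Lambda^{-2}r^{3-j})$. Fix $\Lambda$ large. Then for small $\varepsilon$ all the maps $\hat f$ lie in one class $\mathcal B(M)$, are analytic near $0$, and satisfy $\partial_t\hat f\asymp1$. Moreover
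$$\hat f=f\ \text{ off }V,\qquad \hat f(0)=f(0),\qquad \hat f(V)=f(V).$$

From now on $I_n$, $\ell_n$ and $\mathcal P_n$ refer to $\hat f$. Level $n$ is *free* if $\rho(\hat f)$ lies in a cylinder of length $n$ and $\ell_n\ge\Lambda_1r$. Here $\Lambda_1$ is a constant, taken large enough for all the lemmas of this section.

**Lemma 3.1.** *At a free level, the iterates of $\hat f$ in Theorem 2.1(II) are iterates of $f$. They extend holomorphically, with bounded distortion, to definite complex neighborhoods of $\hat f(I_{n-1})$ and $\hat f(I_n)$.*

*There is $n_0$ such that at free levels $n\ge n_0$ both maps of $\mathcal R^n\hat f$ have Schwarzian derivative at most $-c$. If also $\rho(\hat f)$ is irrational, this pair is controlled.*

*Proof.* We treat $I_{n-1}$; the other interval is handled in the same way. Put $P_i=\hat f^{i+1}(I_{n-1})$ and $d_i=\operatorname{dist}(P_i,0)$ for $0\le i<q_n-1$. Then $d_i\gtrsim\max(|P_i|,\ell_n)$, so definite neighborhoods of these atoms miss $V$.

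The atoms in $A_k\setminus A_{k+1}$, where $A_0=\mathbb T$, satisfy $d_i\asymp\ell_k$ and $|P_i|\lesssim\lambda^{n-k}\ell_k$. Their total length is at most $\ell_k$. Hence
$$\sum_i(|P_i|/d_i)^2\lesssim1.$$
On the complex $cd_i$-neighborhood of $P_i$ we have $|\mathcal Sf|\lesssim d_i^{-2}$. Suppose that on some set the iterates $f^i$, $i<j$, take values in these neighborhoods and have derivative $O(|P_i|/|P_0|)$. Then the chain rule gives $|\mathcal Sf^j|\lesssim|P_0|^{-2}$ on that set.

By Theorem 2.1 this applies on a definite real neighborhood of $P_0$. The nonlinearity $N=(f^j)''/(f^j)'$ solves $N'=\mathcal Sf^j+N^2/2$ and does not blow up there. So $|N|\lesssim1/|P_0|$ on $P_0$.

Now take the disk of radius $c|P_0|$ about a point of $P_0$, and argue by induction on $j$. Suppose that for $i<j$ the derivative $Df^i$ stays within a factor $2$ of its value at the center. The same differential equation gives $|N|\lesssim1/|P_0|$ on the disk. For small $c$ this yields the induction hypothesis for $i=j$.

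Finally, for $x\in I_{n-1}\setminus\{0\}$ the chain rule gives
$$\ell_n^2\,\mathcal S\hat f^{q_n}(x)\le -c+C\ell_n^2+C\sum_i|P_i|^2\le-c+C\lambda^n.$$
The remaining conditions of control follow from the analytic bounds and Theorem 2.1. ∎

With $r=0$, the same proof applies to any compact set of analytic cubic critical circle maps.

At a free level, call $(f^{q_n},f^{q_{n-1}})$, written in the coordinate of $\mathcal R^n\hat f$, the *true pair*. Each of its maps is the rescaled $f$ followed by a map of bounded distortion. Therefore:

- The true pair is holomorphic and bounded on definite complex neighborhoods of its intervals.
- It agrees with $\mathcal R^n\hat f$ off the rescaled $V$, and the two are at distance $O(r/\ell_n)$.
- At $0$, the first derivatives of its maps are $\asymp\varepsilon/\ell_n^2$, with the sign of $\varepsilon$. The second derivatives are $O(|\varepsilon|/\ell_n^2)$, and the third are $\asymp1$.

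**Gluing.** At a free level $y_1\gtrsim1$. Otherwise the map $\eta\xi$ of $\mathcal R^n\hat f$, whose derivative is $O(x^2)$, would have a fixed point near $0$. Then $\rho(\hat f)$ would be an endpoint of the cylinder.

The map $\xi$ is univalent on a definite disk about $-1$, and $\xi(-1)=y_1$. Take a vertical segment at $-1$ of small definite length. Join its ends by straight segments to the ends of its image under $\xi$. Identifying the two sides of this quadrilateral by $\xi$ produces a real-symmetric annulus of definite modulus. Uniformization and the Koebe theorem give a real-symmetric univalent map $\Phi$, defined on a definite neighborhood of $[-1,y_1]$, with
$$\Phi(0)=0,\qquad\Phi'\asymp1,\qquad\Phi\circ\xi=\Phi+1\ \text{ near }-1.$$

For the true pair, define a circle map $G$ by
$$G=\Phi\eta\Phi^{-1}\ \text{ on }\Phi[0,y_1],\qquad G+1=\Phi\eta\xi\Phi^{-1}\ \text{ on }\Phi[-1,0].$$
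By commutation, $G$ is analytic on a strip of definite width, with uniform bounds. The same $\Phi$ turns $\mathcal R^n\hat f$ into a critical circle map $\hat G$.

**Lemma 3.2.** *There is a compact set $\mathcal K$ of analytic critical pairs with the following property. Let $\rho(\hat f)$ be irrational and let $n\ge n_0$ be free. Then there is a pair $\zeta$ with the rotation number of $\mathcal R^{n+1}\hat f$ such that*
$$\operatorname{dist}(\zeta,\mathcal R^{n+1}\hat f)\lesssim r/\ell_n.$$
*All the pairs $\mathcal R^j\zeta$, $j\ge0$, are controlled and lie in $\mathcal K$.*

*Proof.* Subtract from $G$ a combination of $\sin2\pi x$ and $1-\cos2\pi x$ that cancels its first two derivatives at $0$. The coefficients are $O(|\varepsilon|/\ell_n^2)$. The result lies in a compact set of analytic cubic critical circle maps, and it is $O(r/\ell_n)$-close to $\hat G$ in $C^2$. By monotonicity of the rotation number, adding a constant of size $O(r/\ell_n)$ gives a map $G_0$ with $\rho(G_0)=\rho(\hat G)$.

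Consider the commuting pairs
$$\zeta'=\Phi^{-1}(G_0,G_0+1)\Phi,\qquad \zeta''=\Phi^{-1}(\hat G,\hat G+1)\Phi.$$
They have the same rotation number and are $O(r/\ell_n)$-close. If $\mathcal R^n\hat f=(\eta,\xi)$, then $\zeta''=(\eta,\eta\xi)$.

The pair $\zeta'$ has negative Schwarzian derivative. On a small fixed neighborhood of $0$ this holds because its critical point is uniformly cubic. Elsewhere it holds because $\zeta'$ is analytically close to the corresponding compositions of the true pair, whose Schwarzian there is at most $-c$.

Negativity of the Schwarzian passes to compositions. Applying Theorem 2.1 and Lemma 3.1 to $G_0$, we see that $\zeta'$ and its renormalizations satisfy the bounds of control and lie in a fixed compact set.

If $a_{n+1}=1$, then $\zeta''$ is $\mathcal R^{n+1}\hat f$ up to normalization, and we take $\zeta$ to be the normalized $\zeta'$. Otherwise $\zeta''$ is controlled, of height $a_{n+1}-1$, and $\mathcal R\zeta''=\mathcal R^{n+1}\hat f$. We then take $\zeta=\mathcal R\zeta'$ and apply Theorem 2.3. ∎

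Fix $k_0$ larger than the number $n_0$ of the critical Arnold family. Enlarge $\mathcal K$ so that it contains all renormalizations of level at least $k_0$ of critical Arnold maps with irrational rotation number.

**Proposition 3.3.** *Let $\rho(\hat f)$ be irrational, let $k>n_0$, and suppose level $k+m$ is free. Let $g$ be a critical Arnold map such that $\mathcal R^{k_0}g$ and $\mathcal R^k\hat f$ have the same rotation number. Then*
$$\operatorname{dist}(\mathcal R^{k+j}\hat f,\ \mathcal R^{k_0+j}g)\lesssim\lambda^{\min(j,m-j)}\qquad(0\le j\le m).$$

*Proof.* The distances are bounded, so we may assume that $d=\min(j,m-j)$ is large. Put $h=\lfloor cd\rfloor$ with $c$ small.

Lemma 3.2 gives a pair $\zeta$ within $O(r/\ell_{k+j-h})=O(\lambda^{m-j})$ of $\mathcal R^{k+j-h}\hat f$. By Theorem 2.3, $\mathcal R^h\zeta$ is within $O(L^h\lambda^{m-j})$ of $\mathcal R^{k+j}\hat f$. By Theorem 2.4, it is within $O(\lambda^h)$ of $\mathcal R^{k_0+j}g$. For small $c$ both errors are exponentially small in $d$. ∎

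## 4. Almost parabolic passages and comparison of geometry

The errors in Proposition 3.3 are summable. To use this, we need an estimate that does not deteriorate when the height is large.

**Lemma 4.1.** *Let $\zeta,\tilde\zeta$ be controlled pairs of the same height $a$, and let $\delta=\operatorname{dist}(\zeta,\tilde\zeta)+|y_a-\tilde y_a|$. For $1\le j\le a$, $x\in\Delta_a$ and $\tilde x\in\tilde\Delta_a$,*
$$|\eta^{-j}(x)-\tilde\eta^{-j}(\tilde x)|+\left|\log\frac{D\eta^{-j}(x)}{D\tilde\eta^{-j}(\tilde x)}\right|\lesssim|x-\tilde x|+\delta^c .$$

*Proof.* Let $F_i$ be the map $\eta^{-1}:\Delta_{i+1}\to\Delta_i$, written in affine coordinates on $[0,1]$. Its nonlinearity is $O(|\Delta_i|)$, so all compositions of consecutive $F_i$ have bounded nonlinearity. By Theorem 2.2 we may assume that $\delta$ is small. Since $|\Delta_a|\asymp1$, it is enough to prove two things:

(i) $|y_i-\tilde y_i|+\big|\log(|\Delta_i|/|\tilde\Delta_i|)\big|\lesssim\delta^c$ for all $i$;

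(ii) the compositions $F_i\circ\dots\circ F_{a-1}$ for the two pairs are $O(\delta^c)$-close in $C^1$.

Put $i'=\min(i+1,a+1-i)$ and $N=\delta^{-c_1}$, with $c_1$ small. Call $i$ *outer* if $i'\le N$, and *inner* otherwise.

For outer indices, iterate forward from $y_0$ or backward from $y_a$. By Theorem 2.2, all lengths and derivatives involved lie between fixed powers of $N$. So the quantities in (i), and the $C^1$ distance from $F_i$ to $\tilde F_i$, are $O(N^C\delta)$. Choose $c_1$ so that $N^{C+2}\delta\le1$.

A composition over inner indices has nonlinearity $O(1/N)$, so it is $O(1/N)$-close to the identity. This proves (ii).

It remains to prove (i) for inner indices; if there are any, $a$ is large. Let $\varphi(x)=x-\eta(x)$ attain its minimum $\mu$ on $[y_a,y_0]$ at the point $p$. Put $\kappa=\varphi''(p)/2$. Theorem 2.2 gives
$$\mu\asymp a^{-2},\qquad |y_i-p|\lesssim1/i',\qquad \varphi(y_i)=|\Delta_i|\asymp(i')^{-2}.$$
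Taylor's formula at $y_i$, for a large fixed $i$, shows that $\kappa\asymp1$. Thus
$$\varphi=\varphi_0\cdot(1+O(|x-p|)),\qquad \varphi_0(x)=\mu+\kappa(x-p)^2.$$

Set $\psi(x)=\int_x^\infty du/\varphi_0(u)$ and $T=\psi(-\infty)=\pi/\sqrt{\mu\kappa}$. We have $|\varphi'|\lesssim1/i'$ on $\Delta_i$, and therefore
$$\psi(y_{i+1})-\psi(y_i)=1+O(1/i').$$
Both $\psi(y_0)$ and $T-\psi(y_a)$ are bounded. Summing from the nearer end gives
$$\psi(y_i)=i+O(\log 2i')\quad(i\le a/2),\qquad T-\psi(y_i)=a-i+O(\log2i')\quad(i\ge a/2),$$
and $T=a+O(\log a)$. Since $\varphi_0=\mu/\sin^2(\pi\psi/T)$, for inner $i$ we obtain
$$|\Delta_i|=\frac{\pi^2}{\kappa\,a^2\sin^2(\pi i/a)}\left(1+O\!\left(\frac{\log N}{N}\right)\right).$$

The same formula holds for $\tilde\zeta$. The points $p$, $\tilde p$ and all inner $y_i$, $\tilde y_i$ lie within $O(1/N)$ of the last outer point of the forward orbit of $y_0$. Hence $|\kappa-\tilde\kappa|\lesssim1/N$, and (i) follows. ∎

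**Derivative sums.** For $g\in\mathcal B(M)$ put
$$B_n=\{g^{-j}(0):0\le j<q_n\},\qquad \omega(g^{-j}(0))=Dg^j(g^{-j}(0)),$$
$$U_n=\sum_{x\in B_n}\omega(x),\qquad U_{k,n}=\sum_{x\in B_n\cap A_k}\omega(x),\qquad S_n=\sum_{i=1}^{q_n}\frac1{|g^i(I_{n-1})|}.$$
The interval $g^{q_n-j}(I_{n-1})$ contains $g^{-j}(0)$. So Theorem 2.1(II) gives
$$U_n\asymp\ell_nS_n. \tag{4.1}$$

**Lemma 4.2.** *If $\rho(g)$ is irrational, then $U_n\asymp U_k\,U_{k,n}$ for $1\le k\le n$.*

*Proof.* Group the points of $B_n$ according to their first entry $x\in A_k$. The group of $x$ is the backward orbit of $x$ up to its previous visit to $A_k$, that visit excluded. The groups are complete because $g^{-q_n}(0)\in A_k$.

Use the coordinate of $\mathcal R^kg$. If $x\in[-1,y_1]$, the group has $q_k$ points, and its total weight is $\asymp U_k\,\omega(x)$ by Theorem 2.1. If $x\in(y_1,y_0]$, it has $q_{k-1}$ points, and its weight is $\lesssim U_k\,\omega(x)$. In the second case $\eta(x)$ is a point of the first kind, and $\omega(x)=\eta'(x)\,\omega(\eta(x))\lesssim\omega(\eta(x))$. So points of the first kind carry a definite share of $U_{k,n}$. ∎

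**Proposition 4.3.** *In the setting of Proposition 3.3,*
$$\frac{\ell_{k+m}(\hat f)}{\ell_k(\hat f)}\asymp\frac{\ell_{k_0+m}(g)}{\ell_{k_0}(g)},\qquad U_{k,k+m}(\hat f)\asymp U_{k_0,k_0+m}(g).$$

*Proof.* The first ratio is commensurable with the product of the numbers $1/\xi(0)$ over the intervening levels. Proposition 3.3 therefore gives the first assertion.

Number the levels of both maps by $j=0,\dots,m$. Write $A^j$ and $B^j$ for the sets $A$ and $B$ of level $j$, and use the normalized coordinate on $A^j$. Let $\delta_j$ be the sum of the distances between the two pairs at levels $j$ and $j+1$. At level $j$, the number $y_a$ is $1/\xi(0)$ of level $j+1$. So Lemma 4.1 applies with $\delta\lesssim\delta_j$.

The points of $B^m\cap A^0$ for the two maps correspond bijectively, in the same order and with the same itineraries. For such a point $x$, let $x_j$ be its first entry to $A^j$. Either $x_{j+1}$ and $x_j$ are the same point of the circle, or $x_{j+1}=\eta_j^{i_j}(x_j)\in\Delta_a$ for some $1\le i_j\le a$. With $i_j=0$ in the first case,
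$$\omega(x)=\prod_{j<m}D\eta_j^{\,i_j}(x_j). \tag{4.2}$$

Let $e_j(h)$ be the largest distance between corresponding points of $B^{j+h}\cap A^j$. Then $e_j(0)=0$, and Lemma 4.1 gives
$$e_j(h)\lesssim e_{j+1}(h-1)+\delta_j^c.$$
By Theorem 2.1, the gaps of $B^{j+h}$ in $A^j$ have length $O(\lambda^h)$. The correspondence preserves order, so
$$|x_j-\tilde x_j|\lesssim\lambda^h+C^h\max_{j\le i<j+h}\delta_i^c\qquad(1\le h\le m-j).$$
Taking $h$ to be a small multiple of $\min(j,m-j)$, we get $|x_j-\tilde x_j|\lesssim\lambda^{\min(j,m-j)}$.

By Lemma 4.1, the logarithms of corresponding factors in (4.2) differ by $O(\lambda^{\min(j,m-j)})$. These errors have a bounded sum. Thus $\omega(x)\asymp\omega(\tilde x)$ for every $x$. ∎

## 5. Parameter intervals and the exponent

Fix $\varepsilon$. For a word $w$ put
$$J_w=\{t\bmod1:\rho(\hat f_t)\in\operatorname{Cyl}(w)\},\qquad \ell(w)=\inf_{t\in J_w}\ell_{|w|}(\hat f_t).$$

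**Lemma 5.1.** *If $|w|=n$ and $t\in J_w$, then $|J_w|\asymp1/S_n(\hat f_t)$ and $\ell(w)\asymp\ell_n(\hat f_t)$.*

*Proof.* Write $g=\hat f_t$, $I=I_{n-1}$, $S=S_n$ and $\ell=\ell_n$. For $x\in I$ and $1\le j\le q_n$, Theorem 2.1 gives
$$\partial_tg^j(x)\asymp|g^j(I)|\sum_{i=1}^j\frac1{|g^i(I)|},\qquad Dg^j(x)\lesssim\frac{|g^j(I)|}{\ell}. \tag{5.1}$$
In particular, the endpoint $g^{q_{n-1}}(0)$ of $I$ moves with speed $O(\ell S)$. So both endpoints of $g^j(I)$ move with speed $O(|g^j(I)|S)$. It follows that
$$|\partial_t\log S|+|\partial_t\log\ell|\lesssim S.$$

The points $g^{q_n}(0)$ and $g^{q_{n-1}}(0)$ lie on opposite sides of $0$, and both move to the right. The first moves with speed $\asymp\ell S$. Hence $\log(|I_n|/|I_{n-1}|)$ is monotone in $t$, with derivative $\gtrsim S$ in absolute value. This function is bounded, so $\int_{J_w}S\,dt\lesssim1$. Consequently $S$ and $\ell$ vary by bounded factors on $J_w$, and $|J_w|\lesssim1/S$.

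For the opposite inequality, consider the point $g^{2q_n+q_{n-1}}(0)$. By (5.1) it moves with speed $O(\ell S)$. At parameters in $J_{w1}$ and in $J_{w2}$ with irrational rotation number, it lies on opposite sides of $0$, at distance $\gtrsim\ell$. So $|J_w|\gtrsim1/S$. ∎

For the critical Arnold family, write $\mathsf J(w)$ and $\mathsf l(w)$ for the interval $J$ and the number $\ell$ of the word $1^{k_0}w$. Put $\mathsf m(w)=|\mathsf J(w)|$.

**Theorem 5.2 (Comparison Theorem).** *For an admissible family and small $\varepsilon$, let $|v|>n_0$ and $\ell(vw)\ge\Lambda_1r$. Then*
$$\ell(vw)\asymp\ell(v)\,\mathsf l(w),\qquad |J_{vw}|\asymp|J_v|\,\mathsf m(w).$$

*Proof.* Choose $t\in J_{vw}$ with $\rho(\hat f_t)$ irrational. Let $g$ be the critical Arnold map whose continued fraction is obtained from that of $\hat f_t$ by replacing $v$ with $1^{k_0}$. Put $k=|v|$ and $n=|vw|$. By Lemma 5.1, (4.1) and Lemma 4.2,
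$$\frac{|J_{vw}|}{|J_v|}\asymp\frac{\ell_n/\ell_k}{U_{k,n}}.$$
The same holds for $g$. Now apply Proposition 4.3. ∎

Applied to the critical Arnold family itself, the theorem gives
$$\mathsf l(vw)\asymp\mathsf l(v)\mathsf l(w),\qquad \mathsf m(vw)\asymp\mathsf m(v)\mathsf m(w). \tag{5.2}$$
By the real bounds, $c^{|w|}\lesssim\mathsf l(w)\lesssim\lambda^{|w|}$.

A set of words is an *antichain* if none of them is a proper prefix of another. It is a *cut* if every infinite sequence has exactly one prefix in it. It has *scale* $\delta$ if $\mathsf l(w)\asymp\delta$ for all its words.

**Proposition 5.3.** *There is $\beta>0$ such that every cut of scale $\delta\le1$ satisfies $\sum\mathsf m(w)\asymp\delta^{2\beta}$, and every antichain of scale $\delta$ satisfies $\sum\mathsf m(w)\lesssim\delta^{2\beta}$. The constants depend only on those in the definition of scale.*

*Proof.* Let $\mathcal X$ be an antichain and $\mathcal Y$ a cut, both of scale $\delta$. For a large fixed $N$, every word $w1^N$ with $w\in\mathcal X$ has a prefix in $\mathcal Y$. Indeed, its value of $\mathsf l$ is too small for it to be a prefix of a word of $\mathcal Y$.

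The intervals $\mathsf J(w1^N)$ are disjoint, and $\mathsf m(w1^N)\gtrsim\mathsf m(w)$ by (5.2). Therefore
$$\sum_{\mathcal X}\mathsf m\lesssim\sum_{\mathcal Y}\mathsf m .$$
In particular, any two cuts of the same scale have commensurable sums.

Let $\mathcal Y(\delta)$ be the cut formed by the minimal words with $\mathsf l(w)<\delta$. It has scale $\delta$. Let $T(\delta)$ be its sum. Concatenating $\mathcal Y(\delta)$ and $\mathcal Y(\delta')$ gives a cut of scale $\delta\delta'$. So (5.2) yields
$$T(\delta\delta')\asymp T(\delta)T(\delta').$$
Thus $s\mapsto\log T(e^{-s})$ is locally bounded and additive up to a bounded error. By Fekete's lemma it is a linear function plus a bounded one. That is, $T(\delta)\asymp\delta^{2\beta}$ for some real $\beta$.

Finally, $T(\delta)$ is the measure of $\bigcup_{\mathcal Y(\delta)}\mathsf J(w)$. As $\delta\to0$, these sets decrease to a set of parameters with irrational rotation number in the critical Arnold family. This set has measure zero by Świątek's theorem [S]. Hence $\beta>0$. ∎

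The number $\beta$ has been defined from the critical Arnold family alone.

## 6. The crossover scale

Let $\varepsilon\ne0$ be small. Let $\mathcal W$ be the cut formed by the minimal words with $\ell(w)<\Lambda_2r$, where $\Lambda_2\gg\Lambda_1$ is a large constant. For $w\in\mathcal W$ we have $\ell(w)\asymp|\varepsilon|^{1/2}$, and the levels up to $|w|+3$ are free wherever they are defined.

Split each word of $\mathcal W$ as $vw'$ with $|v|=n_0+1$. Then $\ell(v)\asymp1$. By Theorem 5.2, for each $v$ the words $w'$ form a cut of scale $|\varepsilon|^{1/2}$. Also $\sum_v|J_v|\asymp1$. So Theorem 5.2 and Proposition 5.3 give
$$\sum_{w\in\mathcal W}|J_w|\asymp|\varepsilon|^\beta. \tag{6.1}$$
We now return from $\hat f$ to $f$.

### 6.1. Mode-locked parameters

**Lemma 6.1.** *If $t\notin\bigcup_{\mathcal W}J_w$, then $f_{t,\varepsilon}$ is mode-locked.*

*Proof.* The number $\rho(\hat f)=p/q$ is rational, since $\mathcal W$ is a cut. Suppose first that $p/q=[a_1,\dots,a_n,a]$ with $n\ge1$ and $a\ge2$. It lies in the cylinder of $(a_1,\dots,a_n)$, and this word has no prefix in $\mathcal W$. So $\ell_n\ge\Lambda_2r$.

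In the coordinate of $\mathcal R^n\hat f$ we have $\hat f^q=\eta^a\xi$ and $y_0,\dots,y_{a-1}>0$. The points $y_0,\dots,y_{a-2}$ lie to the right of $\eta^{-1}(0)\gtrsim1$, where $\eta$ has bounded nonlinearity. The intervals $\Delta_i$ have disjoint interiors, and $|\Delta_0|\asymp1$. So $D\eta^a$ is bounded on a definite neighborhood of $y_0$. Consequently
$$D\hat f^{q-1}\lesssim\ell_n^{-2}\quad\text{on }\hat f(4V)=f(4V).$$
If $p/q$ is $0$ or $1/a$, the same argument applies with $\hat f$ in place of $\eta$ and $1$ in place of $\ell_n$.

Both $f'$ and $\hat f'$ are $O(r^2)$ on $4V$. For large $\Lambda_2$, the maps $\hat f^q$ and $\hat f^{q-1}\circ f$ therefore have derivative at most $1/10$ in absolute value there.

Suppose $|\hat f^q(0)|\le2r$. Then both maps send $4V$ into itself. This interval lies in the immediate basin of an attracting cycle of $\hat f$, so its first $q-1$ images miss it. Hence $f^q=\hat f^{q-1}\circ f$ on $4V$, and $V$ is attracted to a cycle of $f$ with rotation number $p/q$.

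Suppose $|\hat f^q(0)|>2r$. Then $\hat f^q(V)\cap V=\emptyset$, and $V$ lies in a gap of the set of periodic points of $\hat f$. The map $\hat f^q$ moves the points of this gap monotonically. Iterates of order not divisible by $q$ move the gap off itself. So $V$ never returns to itself.

In both cases, an orbit of $f$ either converges to the attracting cycle or eventually avoids $V$. An orbit that avoids $V$ is an orbit of $\hat f$. ∎

### 6.2. Quasiperiodic parameters

Fix $w=(a_1,\dots,a_n)\in\mathcal W$. Choose $t_1\in J_{w2}$ and $t_2\in J_{w5}$ for which $\rho(\hat f)$ is irrational. The interval between $t_1$ and $t_2$ lies in $J_w$.

**Lemma 6.2.** *Let $g$ be a nondecreasing circle map equal to $\hat f_{t_1}$ off $V$. Then $\rho(g)=[a_1,\dots,a_n+x]$ with $x\in[1/3,1/2]$. At $t_2$ the same holds with $x\in[1/6,1/5]$.*

*Proof.* Level $n+3$ is free, so $V\subset A_{n+3}$. The point $r$ does not return to $A_{n+3}$ before time $q_{n+2}\ge q_{n+1}+q_n$. Up to that time its orbits under $g$ and $\hat f$ coincide. The signs of its displacements at times $q_{n+1}$ and $q_{n+1}+q_n$ place $\rho(g)$ in the closure of the relevant cylinder of length $n+1$. ∎

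**Lemma 6.3.** *For $\varepsilon>0$, the set of $t\in J_w$ with $\rho(f_t)\notin\mathbb Q$ has measure $\gtrsim|J_w|$.*

*Proof.* Fix a compact set $\mathcal D\subset(1/5,1/3)$ of positive measure whose elements satisfy one Diophantine condition. Let $E$ be the set of $t$ between $t_1$ and $t_2$ for which $\rho(f_t)=[a_1,\dots,a_n+x]$ with $x\in\mathcal D$. By Lemma 6.2 every $x\in\mathcal D$ occurs. Hence
$$\operatorname{Leb}\rho(E)\asymp q_n^{-2}.$$

Take $t\in E$ and glue the true pair of level $n$ as in §3. Since $\varepsilon/\ell_n^2\asymp1$, the map $G$ belongs to a compact set of analytic *diffeomorphisms*. Its rotation number is $-x$.

By the Herman–Yoccoz theorem [H1, Yo], $G$ is analytically conjugate to a rotation. Arnold's local theorem [A] makes the bounds on the conjugacy locally uniform for $x\in\mathcal D$. By compactness, its derivative is $\asymp1$.

Let $h$ linearize $f_t$. The glued interval has $h$-length $|q_{n-1}\rho-p_{n-1}|\asymp1/q_n$, and on it $h$ is proportional to the linearizing coordinate of $G$. So $h'\asymp1/(q_n\ell_n)$ on that interval. The same bound holds on the rest of $A_n$, which $\eta$ maps into the glued interval with derivative $\asymp1$.

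The first entry maps to $A_n$ are the same for $f$ and $\hat f$. From Theorem 2.1 and the identity $h'=(h'\circ f^j)\,Df^j$ we obtain
$$h'\asymp\frac1{q_n|P|}\quad\text{on each atom }P\in\mathcal P_n.$$

The rotation number is differentiable at any parameter where the map is $C^1$-conjugate to an irrational rotation [H1]. Its derivative is given by the integral below, and so
$$\frac{d\rho}{dt}=\int_{\mathbb T}h'(f(x))\,\partial_tf(x)\,h'(x)\,dx\lesssim\int_{\mathbb T}(h')^2\,dx\lesssim\frac{S_n}{q_n^2}\qquad(t\in E).$$
By Lemma 5.1, $\operatorname{Leb}\rho(E)\lesssim q_n^{-2}|J_w|^{-1}\operatorname{Leb}E$. The claim follows. ∎

### 6.3. Chaotic parameters

We use three classical facts.

1. An analytic circle map has no wandering intervals. If it has critical points, all its cycles of sufficiently large period are hyperbolic repelling [MS, Ch. IV].
2. For every family in a small $C^3$ neighborhood of the quadratic family $x\mapsto\mu-x^2$, $\mu\in[0,3]$, the stochastic parameters have measure at least a fixed positive constant. This is Jakobson's theorem [J]; for the uniformity see [DRV, LT].
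3. A degree one circle map whose rotation interval is not a point has positive entropy [ALM].

**Lemma 6.4.** *For $\varepsilon<0$ and $w\in\mathcal W$, the set of $t\in J_w$ for which $f_t$ is stochastic and has a nondegenerate rotation interval has measure $\gtrsim|J_w|$.*

*Proof.* **Step 1: a limiting family.** Parametrize the interval between $t_1$ and $t_2$ affinely by $s\in[0,1]$. Its length is $\asymp1/S_n$, by the proof of Lemma 5.1 applied to the point $\eta^3(\xi(0))$. Rescale the true pairs $(\eta_s,\xi_s)$ of level $n$ by a factor $\asymp\ell_n$ that does not depend on $s$. Orient $s$ suitably. Then (5.1) gives $\partial_s\eta_s\asymp1$ and $\partial_s\xi_s\ge0$.

All derivatives of these maps in $(x,s)$ are uniformly bounded. To see this, consider $h_j=f_t^j$ on the complex neighborhood of $P_0$ from Lemma 3.1. We have
$$\partial_th_j=h_j'\sum_{i=1}^j\frac{(\partial_tf)\circ h_{i-1}}{h_i'}.$$
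Measure $x$ in units of $|P_0|$, $h_j$ in units of $|P_j|$, and $t$ in units of $1/S_n$. Then $|h_j'|\asymp1$, and the sum acquires coefficients $1/(S_n|P_i|)$, whose total is bounded. Differentiate repeatedly in $t$ and use Cauchy estimates on shrinking neighborhoods. By induction this bounds the derivatives of every order. The first iterate of $f$ causes no loss, because $S_n\gtrsim\ell_n^{-3}$.

Suppose the lemma fails along a sequence of pairs $(\varepsilon,w)$. Pass to a $C^\infty$ limit of the rescaled families, and glue it into a continuous family $G_s$ of analytic circle maps. Since $|\varepsilon|/\ell_n^2\asymp1$ is small, each $G_s$ has exactly two critical points. These are a nondegenerate maximum $c_1$ and a nondegenerate minimum $c_2>c_1$. We shall find a robust window of stochastic parameters in this family.

For $\theta\in[G(c_2),G(c_1)]$, let $F_\theta\supset[c_1,c_2]$ be the interval between the extreme preimages of $\theta$ near the fold. Let $G^\theta$ be the nondecreasing map equal to $\theta$ on $F_\theta$ and to $G$ elsewhere. For $\theta=G(c_1)$ write $G^+$ and $F_+$. The number $\rho(G^+)$ is the upper end of the rotation interval of $G$.

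By Lemma 6.2, the continuous function $\rho^+(s)=\rho(G_s^+)$ is not constant. Choose an interior parameter $s_0$ at which $\rho^+$ is irrational and not locally constant. Put $G=G_{s_0}$.

**Step 2: a repelling cycle with a backward orbit from $c_1$.** The function $\theta\mapsto\rho(G^\theta)$ is not constant. Otherwise it would be irrational throughout, and no $\theta$ would ever enter $F_\theta$. All iterates of $G$ would then be monotone on $[G(c_2),G(c_1)]$, and no point of this interval would be attracted to a cycle. This contradicts the absence of wandering intervals.

Take $p/q$ in the interior of the range of this function, with $q$ large. By the intermediate value theorem, there is an interior $\theta$ for which $c_2$ is periodic under $G^\theta$ with rotation number $p/q$. Let $P$ be the nearest periodic point of $G^\theta$ to the left of $c_2$. Then
$$(G^\theta)^q-p>\mathrm{id}\quad\text{on }(P,c_2).$$
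Near each point of the cycle of $c_2$, the map $(G^\theta)^q$ is constant. So $P$ is not on that cycle, and its orbit avoids $F_\theta$. Thus $P$ lies on a cycle of $G$ along which $G'>0$. This cycle is hyperbolic repelling because $q$ is large.

The point $c_1\in(P,c_2)$ has a backward orbit under $G^\theta$ that converges to the cycle of $P$. This backward orbit avoids $F_\theta$, since every point of $F_\theta$ maps into the cycle of $c_2$. So it is a backward orbit of $G$ containing no critical point. Both the cycle and the backward orbit persist for $s$ near $s_0$.

**Step 3: a homoclinic tangency.** We have $p/q<\rho^+(s_0)$. So the cycle of $P$ is not a cycle of $G^+$, and it has a point $P'$ in the interior of $F_+$. This remains true for $s$ near $s_0$.

Choose a rational $p'/q'$ strictly between two values of $\rho^+$ taken near $s_0$. By the intermediate value theorem, there is a nearby $s_1$ at which $P'$ is periodic under $G^+_{s_1}$ with rotation number $p'/q'$. This cycle meets $F_+$ only once, and $G^+(P')=G(c_1)$. Hence
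$$G_{s_1}^{q'}(c_1)=P',$$
and $G'_{s_1}>0$ at all the intermediate points.

Compute in the coordinate of the pairs. Each step of $G_s$ is $\eta_s$ or $\eta_s\xi_s$, and has positive $s$-derivative. So the image of $c_1$ moves to the right as $s$ increases. The repelling point $P'$, whose cycle also has positive derivatives, moves to the left. Thus the connection unfolds transversally.

**Step 4: a quadratic window.** Use a linearizing coordinate at $P'$, and let $\nu_s>1$ be the multiplier. Consider the return to a neighborhood of $c_1$ that makes $N$ turns near the cycle and then follows the orbit found in Step 2. It has the form
$$x\mapsto\psi_s\big(\nu_s^N\phi_s(x)\big).$$
Here $\psi_s$ is a local diffeomorphism, and $\phi_s$ has a quadratic critical point whose value crosses $0$ transversally at $s_1$. Recenter, and rescale $x$ and $s$ by factors of order $\nu_{s_1}^{-N}$ and $\nu_{s_1}^{-2N}$. As $N\to\infty$, these families converge in $C^3$ to the quadratic family. This is the one-dimensional case of [PT, Ch. 3].

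Fix a large $N$. The resulting window persists in the families converging to our limit. By fact 2, they have stochastic parameters in it on a set of $s$-measure bounded below. Throughout the window, the upper rotation number exceeds that of the cycle of $P$.

Both properties pass from the return map to $f_t$. The corresponding set of $t$ has measure $\gtrsim1/S_n\asymp|J_w|$. This contradicts the choice of the sequence. ∎

## 7. Conclusions

*Proof of Theorem A.* By Lemma 6.1, every parameter with irrational rotation number lies in one of the disjoint intervals $J_w$, $w\in\mathcal W$. By Lemma 6.3, such parameters fill a definite proportion of each of these intervals. The theorem follows from (6.1). ∎

*Proof of Theorem B.* A mode-locked map has a one-point rotation interval, and all its ergodic measures are periodic. So it has none of the four properties. Lemma 6.1 and (6.1) give the upper bounds. The parameters found in Lemma 6.4 have all four properties, and summing over $\mathcal W$ gives the lower bounds. ∎

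*Proof of Theorem C.* By Theorem 5.2, for large $n$ the sum in the statement is commensurable with $Z_{n-n_0-1}(\sigma)$, where
$$Z_n(\sigma)=\sum_{|w|=n}\mathsf m(w)\,\mathsf l(w)^{-2\sigma}.$$
These sums are finite. By (5.2) they satisfy $Z_{n+k}\asymp Z_nZ_k$, so $Z_n(\sigma)\asymp e^{n\Pi(\sigma)}$ for some number $\Pi(\sigma)$. The bounds $c^{|w|}\lesssim\mathsf l(w)\lesssim\lambda^{|w|}$ show that $\Pi$ is continuous and strictly increasing.

The words with $\mathsf l(w)\in[2^{-k-1},2^{-k})$ split into a bounded number of antichains. Each word belongs to a bounded number of the cuts $\mathcal Y(2^{-k})$. Proposition 5.3 therefore gives
$$\sum_nZ_n(\sigma)\asymp\sum_k2^{2k(\sigma-\beta)},$$
in the sense that the two series converge or diverge together. So $\Pi(\sigma)<0$ exactly when $\sigma<\beta$. Hence $\beta$ is the unique zero of $\Pi$. ∎
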